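\documentclass[12pt]{article}
\usepackage{fullpage,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ecc}{ecc}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Imag}{Im}

\title{A uniformly quasiregular map of the three-sphere\\ with a rotation domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a non-injective uniformly quasiregular map $S^3\to S^3$ that has a rotation domain. The domain is a solid torus, on which the map is quasiconformally conjugate to a prescribed badly approximable rotation. Thus every case in the Hinkkanen--Martin--Mayer classification of invariant Fatou components occurs in dimension three. In place of the measurable Riemann mapping theorem, we use a new straightening theorem for thin sets.
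\end{abstract}

\section{Introduction}

Since the work of Siegel it has been known that a non-injective rational map can act as an irrational rotation on a component of its Fatou set. The purpose of this article is to show that the same phenomenon occurs in three dimensions.

A continuous map $f:S^n\to S^n$ of Sobolev class $W^{1,n}$ is \emph{$K$-quasiregular} if $\|Df\|^n\le KJ_f$ almost everywhere; see \cite{R}. It is \emph{uniformly quasiregular} if one value of $K$ serves for all its iterates. For such maps the Fatou set is defined by normality, as in the plane. Hinkkanen, Martin and Mayer classified the invariant components. We quote their result in the form given in \cite[Theorem 2.3]{FM}.

\begin{thmA}[\cite{HMM}]
Let $f:S^n\to S^n$ be uniformly quasiregular of degree at least two, and let $\Omega$ be a Fatou component with $f(\Omega)\subseteq\Omega$. Then $\Omega$ is an attracting, superattracting or parabolic basin, or else some limit function of the iterates on $\Omega$ is non-constant. In the last case $f$ maps $\Omega$ homeomorphically onto itself.
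\end{thmA}

Components of the last kind are called \emph{rotation domains}. For $n\ge3$, basins of the three other kinds were constructed in \cite{IM1}, \cite{May} and \cite{HMM}. Whether a rotation domain can exist is a long-standing question; see \cite[Chapter 21]{IM2} and \cite[\S11]{Ma}. There has been much recent progress on uniformly quasiregular dynamics, including a Denjoy--Wolff theorem \cite{F1}, the density of repelling periodic points \cite{F2} and several new kinds of example \cite{FM,FM2,MP}. As far as we know, however, no example with a rotation domain has been found on any sphere of dimension greater than two.

In the plane, Siegel discs of bounded type can be produced by surgery: one builds a quasiregular model and straightens it with the measurable Riemann mapping theorem \cite{Do}. That theorem has no counterpart in space, and the known examples rest on conformal traps and on constructions of Latt\`es type. We shall nevertheless follow the plan of building a model and straightening it.

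The model grows out of the quasiregular tangent function of Fletcher and Nicks \cite{FN}, which is a Zorich map followed by a M\"obius map. We use a tangent function of very short period, and let one of its asymptotic values move with the point at which the function is evaluated. Such a map can be joined to the identity, in the way that Nicks and Sixsmith \cite{NS} joined the identity to the sum of the identity and a Zorich map. The straightening combines wrinkling, an idea that goes back to Nash \cite{Na}, with the stretching of a small set along lines that meet it in little length, which is familiar from \cite{ACP}.

\section{Statement of results}\label{sect:results}

We regard $S^3$ as the unit sphere in $\C^2$ and consider the solid tori
\[ U=\{|z_1|>|z_2|\},\qquad O=\{|z_1|<|z_2|\}. \]
For $\alpha\in\R^2$, both are invariant under the rotation
\[ R(z_1,z_2)=(e^{2\pi i\alpha_1}z_1,\,e^{2\pi i\alpha_2}z_2). \]
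The vector $\alpha$ is \emph{badly approximable} if $\inf_{j\ge1}j^{1/2}\dist(j\alpha,\Z^2)>0$. An example is $(2^{1/3},2^{2/3})$.

\begin{theorem}\label{thm:main}
Let $\alpha$ be badly approximable. Then there exist a uniformly quasiregular map $\tilde f:S^3\to S^3$ of degree at least two and a quasiconformal embedding $\psi:U\to S^3$ such that $\psi(U)$ is a component of the Fatou set of $\tilde f$ and
\[ \tilde f\circ\psi=\psi\circ R\quad\mbox{on }U. \]
\end{theorem}

The degree of our map is finite but very large, and its rotation domain contains no periodic point. We do not know whether a rotation domain can contain a fixed point, or whether the arithmetic condition is needed. Nor do we treat dimensions above three.

The second result is the straightening theorem. By an \emph{ellipsoid} we mean a closed solid ellipsoid in $\R^3$ centred at the origin. If its axes are $a_1\ge a_2\ge a_3$, then we put $\ecc=a_1^2/(a_2a_3)$.

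\begin{theorem}\label{thm:straight}
Let $\eps_0>0$ be sufficiently small and then let $\lambda$ be sufficiently large. Put $\Delta=\lambda^{\eps_0}$ and $\delta=\lambda^{-1/50}$, and write $\E\sim\E'$ if $\Delta^{-1}\E\subseteq\E'\subseteq\Delta\E$. Suppose that we are given bounded sets $Z_1\supseteq Z_2\supseteq\cdots$ in $\R^3$ and ellipsoids $\E_i(x)$, for $i\ge0$ and $x\in\R^3$, where $\E_0(x)$ is a fixed ball of radius at most $1$. Assume that, for all $i$ and $x$,
\begin{enumerate}
\item[(a)] $\E_i(y)\sim\E_i(x)$ whenever $y\in x+\E_i(x)$;
\item[(b)] $\E_{i+1}(x)\sim\lambda^{-1}\E_i(x)$;
\item[(c)] the set $\big(Z_{i+1}\cap(x+\E_i(x))\big)+\delta\E_i(x)$ has volume at most $\delta^{1/4}\vol\E_i(x)$.
\end{enumerate}
Then there are diffeomorphisms $\phi_0=\mathrm{id},\phi_1,\phi_2,\ldots$ of $\R^3$ such that
\begin{enumerate}
\item[(i)] $|\phi_{i+1}-\phi_i|\le2^{1-i}$, and $\phi_{i+1}=\phi_i$ outside $\bigcup_{z\in Z_{i+1}}(z+\E_i(z))$;
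\item[(ii)] the functions $e_i(x)=\ecc\big(D\phi_i(x)\E_i(x)\big)$ satisfy $e_{i+1}\le\lambda e_i$ everywhere and $e_i\le\lambda^{23}$ on $Z_i$;
\item[(iii)] $\phi_i$ depends only on the data with index at most $i$.
\end{enumerate}
\end{theorem}

The given ellipsoids may become exponentially eccentric as $i$ grows. The theorem says that on a thin set this can be undone by a change of variable.

We prove Theorem~\ref{thm:straight} in Section~\ref{sect:straight}. In Section~\ref{sect:model} we construct a model $f=R\circ g$. Here $g$ is the identity outside a spindle in $O$, resembles a tangent function in a thin wall around the spindle, and throws the inside into $U$. The wall has infinitely many zeros and poles, and to obtain finite degree we cancel these in pairs by long handles. The wall causes little distortion compared with its expansion, but the handles cause a great deal. In Section~\ref{sect:expanding} we reparametrize them so that this happens only rarely along any orbit. Section~\ref{sect:distortion} contains the estimates behind (a), (b) and (c), and Theorem~\ref{thm:main} is proved in Section~\ref{sect:proof}.

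\section{Proof of Theorem \ref{thm:straight}}\label{sect:straight}

In this section $C$ denotes absolute constants. We put $\ell=\delta^{1/40}$ and take $\eps_0$ so small that every power $\Delta^C$ below is at most $\ell^{-1/10}$. The following lemma enlarges the volume of very flat ellipsoids without much change to their diameter.

\begin{lemma}\label{lem:step}
For each $p\in\R^3$ let $B_p$ be an ellipsoid, with associated norm $\|\cdot\|_p$. Suppose that the norms at $p$ and $p'$ agree within a factor $2\Delta$ whenever $p'\in p+\frac12B_p$. Let $Z$ be a bounded set such that
\begin{equation}\label{eq:thin}
\vol\Big(\big(Z\cap(p+\tfrac12B_p)\big)+\tfrac\delta2B_p\Big)\le2\delta^{1/4}\vol B_p\quad\mbox{for all }p,
\end{equation}
and let $e$ be a unit vector. Then there is a diffeomorphism $\Psi$, equal to the identity outside $\bigcup_{z\in Z}(z+\frac12B_z)$, with the following properties at every $p$.
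\begin{enumerate}
\item[(i)] $\|\Psi(p)-p\|_p\le1$, $\|D\Psi(p)^{\pm1}\|_p\le\delta^{-3}$ and $\|D^2\Psi(p)\|_p\le\delta^{-5}$.
\item[(ii)] $\diam D\Psi(p)B_p\le C\diam B_p$ and $\det D\Psi(p)\ge1/C$.
\item[(iii)] $\det D\Psi(p)\ge\ell^{-1/2}/C$ if $p\in Z$ and $\|e\|_p\diam B_p\ge\lambda^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a maximal set of points $a\in Z$ for which the sets $a+\Delta^{-3}B_a$ are disjoint. It is finite, the sets $a+\frac1{10}B_a$ cover $Z$, and each set $a+\frac12B_a$ meets at most $\Delta^C$ others.

We first wrinkle $Z$ so that lines parallel to $e$ meet it in little length. In the same way as above, cover $\bigcup(a+\frac14B_a)$ by sets $b+\ell B_b$ whose doubles have overlap at most $\Delta^C$. Let $\chi_b$ be a standard cut-off function, equal to $1$ on $b+\ell B_b$ and supported in its double. Put
\[ \Psi_1(p)=p+\sum_b\chi_b(p)\xi_b, \]
where the $\xi_b$ are independent random vectors, uniformly distributed in $\ell\Delta^{-C_1}B_b$. If $C_1$ is large, then $\|D\Psi_1(p)-I\|_p\le\Delta^{-3}$, and so $\Psi_1$ is a diffeomorphism.

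Fix $a$ and measure lengths by $\|\cdot\|_a$. Call $p\in a+\frac14B_a$ \emph{bad} if $\Psi_1(p)$ is within $\delta/2$ of $Z\cap(a+\frac12B_a)$. By \eqref{eq:thin}, this has probability at most $\Delta^C\ell^{-3}\delta^{1/4}\le\ell^6$. Take a $\delta^2$-dense family of $C\delta^{-4}=C\ell^{-160}$ chords of $a+\frac14B_a$ parallel to $e$, and divide each into at most $1/\ell$ segments of length at most $\ell$. Call a segment bad if its bad points have length more than $\ell^2$. This has probability at most $\ell^5$, and segments at mutual distance more than $\Delta^C\ell$ are independent. Hence the probability that some chord contains $41$ bad segments so separated is at most
\[ C\ell^{-160}(\ell^{-1}\ell^5)^{41}=C\ell^4. \]
This event is independent of the corresponding events for all but $\Delta^C$ other points $a$. By the Lov\'asz local lemma \cite{EL}, we may choose the $\xi_b$ so that none of these events occurs. The bad points of each chord then have length at most $\Delta^C\ell$.

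We now stretch along $e$. Let $\varrho_a$ take values in $[0,1]$, equal $1$ on $\Psi_1^{-1}(Z)\cap(a+\frac19B_a)$, vanish outside the $\delta^2$-neighbourhood of this set, and have $k$th derivatives $O(\delta^{-2k})$. Use co-ordinates $(p',\tau)$ centred at $a$ and orthonormal for $\|\cdot\|_a$, with $e$ along the last axis. By our choice of the $\xi_b$,
\[ m_a(p'):=\int\varrho_a(p',\tau)\,d\tau\le\Delta^C\ell. \]
Fix a bump function $\beta\ge0$ of integral $1$ supported in $[-\frac1{10},\frac1{10}]$, and define
\[ u_a(p',\tau)=\int_{-\infty}^\tau\big(\varrho_a(p',s)-m_a(p')\beta(s)\big)\,ds,\qquad
\Psi_2(p)=p+\ell^{-1/2}\sum_a u_a(p)\frac{e}{\|e\|_a}, \]
where the sum is only over those $a$ with $\|e\|_a\diam B_a\ge\lambda$. Each $u_a$ is supported in $a+\frac14B_a$, and
\[ \det D\Psi_2=1+\ell^{-1/2}\sum_a(\varrho_a-m_a\beta)\ge\tfrac12+\ell^{-1/2}\sum_a\varrho_a. \]
So $\Psi_2$ is increasing on every line parallel to $e$, and is a diffeomorphism.

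Put $\Psi=\Psi_2\circ\Psi_1^{-1}$. The determinant bounds follow from the last display, and (i) follows from $|u_a|\le\Delta^C\ell$ and the bounds on the derivatives of $\varrho_a$. Finally, for $\xi\in B_p$ our restriction on $a$ shows that the Euclidean length of $D\Psi_2(p)\xi-\xi$ is at most $\Delta^C\ell^{-1/2}\delta^{-2}\lambda^{-1}\diam B_p$. This gives the diameter bound.
\end{proof}

To prove Theorem~\ref{thm:straight}, we construct the $\phi_i$ inductively so that $D\phi_i(x)^{-1}D^2\phi_i(x)$ has norm at most $\lambda^{-1/2}$ with respect to $\E_i(x)$. By (a), this implies that $D\phi_i(x)^{-1}D\phi_i(y)$ is within $\Delta^C\lambda^{-1/2}$ of the identity on $x+\E_i(x)$. Hence Lemma~\ref{lem:step} applies to
\[ B_{\phi_i(x)}=D\phi_i(x)\E_i(x),\qquad Z=\phi_i(Z_{i+1}). \]
We let $e$ run cyclically through the three co-ordinate vectors as $i$ increases, and put $\phi_{i+1}=\Psi\circ\phi_i$. By (b), the new second derivative bound is $2\delta^{-8}\Delta^3/\lambda\le\lambda^{-1/2}$, as required. At each step the diameters of the ellipsoids $B_p$ are multiplied by at most $C\Delta/\lambda$, which gives (i). Fixing one choice of $\Psi$ for each input gives (iii).

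Each step multiplies $e_i(x)$ by at most $C\Delta^6\le\lambda$. Suppose that $e_i(x)>\lambda^{20}$ and $x\in Z_{i+3}$. Then $\|e\|_p\diam B_p\ge\lambda^9$ at $p=\phi_i(x)$ for some co-ordinate vector $e$. This quantity changes by a factor of at most $\Delta^2\delta^{-6}\le\lambda$ at each step. So Lemma~\ref{lem:step}(iii) applies at one of the next three steps, and
\[ e_{i+3}(x)\le C\Delta^{18}\ell^{1/2}e_i(x)\le e_i(x). \]
Part (ii) now follows by induction. \qed

\section{The model mapping $f$}\label{sect:model}

We fix $\eps_0$ as in Theorem~\ref{thm:straight}, with $\eps_0<10^{-4}$, and put $\eps=\eps_0/5$. The model depends on two large integers, $N$ chosen first and then $M$. Constants may change from line to line according to these rules: $C$ depends only on $\alpha$; $L$ has the form $C(\log N)^C$; $K_N$ depends on $N$ but not on $M$; and $K$ may depend on both.

Lengths are spherical unless we say otherwise. We put $t(x)=\dist(x,\partial U)$ and call $|dx|/t(x)$ the \emph{$t$-metric} on $O$. The rotation $R$ is an isometry of both metrics. The \emph{distortion} of a linear map is the ratio of its extreme singular values. A map is \emph{BLD} if it is Lipschitz and its Jacobian is bounded below by a positive constant. Such maps are quasiregular, and their local multiplicity is bounded by a power of the ratio between the bounds for their singular values \cite{MV}.

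\subsection{The spindle}

The arc $\{z_1\in\R,\ z_2>0\}\cap\overline O$ is a diameter of a meridian disc of $O$. Let $c_1,c_2\in\partial U$ be its ends, and put
\[ r(x)=\dist(x,\{c_1,c_2\}),\qquad q(x)=r(x)/t(x)\ge1. \]
Take a smooth closed ball in $\overline U$ that is a thin relative neighbourhood of a half-meridian from $c_1$ to $c_2$. Its complement $\B\supset O$ is an open ball in which our arc is unknotted. So there are smooth \emph{model co-ordinates} $S^3\to\R^3\cup\{\infty\}$ in which $\B$ is the upper half-space, the arc is the vertical axis, $c_1=0$ and $c_2=\infty$. We arrange that near $c_1$ these co-ordinates are the two angles and the signed distance to $\partial U$, and that the same holds near $c_2$ after an inversion. Let $\lev(x)$ be the logarithm of the norm of $x$ in model co-ordinates. The model metric $|dx|/|x|$ is comparable to the spherical metric divided by $r$.

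The \emph{spindle} $S$ is the closed neighbourhood of the axis, in the hyperbolic metric of $\B$, of a small fixed radius. Then $S\subset O$, and $t$, $r$ and $\dist(\cdot,\partial\B)$ are comparable near $S$. Let $S'$ be the neighbourhood of half the radius.

\begin{lemma}\label{lem:rot}
After a small perturbation of the co-ordinates, there is $C_0$ such that the following hold for all $y\in O$, where $t=t(y)$.
\begin{enumerate}
\item[(i)] $R^jy\in S'$ for some $1\le j\le C_0t^{-2}$.
\item[(ii)] $r(y)+r(R^jy)\ge j^{-1/2}/C$ for $j\ge1$. For $b\ge1$, at most $Cb^2$ integers $|j|\le10C_0t^{-2}$ satisfy $q(R^jy)\le b$.
\item[(iii)] If $0<|j|\le10C_0t^{-2}$ and both $\partial S$ and $R^j\partial S$ pass within $t/C$ of $y$, then their tangent planes there make an angle of at least $1/C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Any $n$ consecutive multiples of $\alpha$ are $n^{-1/2}/C$-separated in $\R^2/\Z^2$. By transference \cite[Chapter V]{Ca}, they are also $Cn^{-1/2}$-dense. The angular co-ordinates of $c_1$ and $c_2$ differ by $(\frac12,0)$, and the distance from $j\alpha$ to this point is at least $\frac12\dist(2j\alpha,\Z^2)$. Since the axis meets every level of $t$ in $O$, parts (i) and (ii) follow.

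When $t$ is small, the surfaces in (iii) are horizontal translates of one circular cone, with vertices at least $t/C$ apart, and the claim is clear. The remaining case involves a compact part of $\partial S$ and finitely many $j$. As $R^j$ has no fixed points, a generic perturbation makes all these intersections transverse.
\end{proof}

\subsection{The wall}

A \emph{winding map} is one that takes the form $(\rho,\theta,z)\mapsto(\rho,2\theta,z)$ in suitable smooth cylindrical co-ordinates. The next lemma is a variant of the interpolation in \cite{NS}. We include a proof because we need the branch set to be smooth.

\begin{lemma}\label{lem:E}
There is a map $E:\R^2\times\R\to\R^3$ such that $E(z,s)-(z,0)$ is $(2\pi\Z)^2$-periodic in $z$, and
\begin{enumerate}
\item[(i)] $E$ is the identity for $s\le1$;
\item[(ii)] $E(z,s)=(z,0)+e^s\Lambda(z)$ for large $s$, where $\Lambda$ is a two-fold branched cover of the unit sphere by the torus $T^2=\R^2/(2\pi\Z)^2$;
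\item[(iii)] off a smooth periodic one-manifold $\Gamma_0$, the map $E$ is smooth and sense-preserving, with all singular values comparable to $e^s$ for $s\ge0$;
\item[(iv)] near $\Gamma_0$, it is the sum of a winding map and a smooth map.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with the function $\zeta+\eta e^{-i\zeta}$ of $\zeta=x+is$, where $\eta>0$ is small. By cutting off, and by replacing the simple critical points with planar winding maps, we obtain $\beta:\C\to\C$ equal to $\zeta$ for $s\le1$ and to $x+\eta e^{s-ix}$ for large $s$. We define $E$ in three successive layers.

In the first layer, $E(x,y,s)=(\Real\beta(x+is),\,y,\,\Imag\beta(x+is))$. For large $s$ this is $(x,y,0)+\eta e^sn(x)$, where $n(x)=(\cos x,0,-\sin x)$. We stop when $\eta e^s$ reaches a large number $a$. In the second layer, with a new parameter $s\ge0$, we use
\[ \big(x,\,\Real\beta(y+is),\,0\big)+\big(a+\Imag\beta(y+is)\big)n(x). \]
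This is $\mathrm{id}\times\beta$ followed by the map $(x,y,\rho)\mapsto(x,y,0)+\rho n(x)$, whose Jacobian $\rho-\sin x$ is positive. When $\eta e^s=a\varrho$ with $\frac14\le\varrho\le\frac13$, it equals $(x,y,0)+a\Upsilon$, where
\[ \Upsilon(x,y,\varrho)=(0,\varrho\cos y,0)+(1-\varrho\sin y)n(x). \]
Thus $\Upsilon$ gives tubular co-ordinates about the unit circle of the $(x_1,x_3)$-plane. Let $N_1$ be the solid torus $\varrho\le\frac13$.

For the third layer, let $\iota$ be the half-turn about the line $\{x_2=5,\ x_3=0\}$, and let $N_2$ be a thin $\iota$-invariant tubular neighbourhood of the circle formed by the $x_2$-axis and $\infty$. The region between $N_1$ and $N_2$ is a product of $T^2$ and an interval, and we continue $\Upsilon$ as a parametrization of it. Now compose with the quotient map $S^3\to S^3/\iota\cong S^3$. This is a winding map that is injective on a ball containing $N_1$, and it takes $N_2$ to a ball. We may therefore normalize it to be the identity on $N_1$ and to take $N_2$ to $\{|x|\ge2\}$. On $\partial N_2$ it is a two-fold branched cover $2\Lambda$. After matching collars, $\Upsilon$ continues as $\varrho\Lambda$ for $\varrho\ge2$.

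The extended $\Upsilon$ does not depend on $a$. So, for large $a$, the term $(x,y,0)$ is a small Lipschitz perturbation of $a\Upsilon$. We finish by joining the three parameter intervals so that $a\varrho=e^s$ for large $s$.
\end{proof}

We transplant $E$ to $\partial S$, working in model co-ordinates. Let $A$ be a M\"obius map from the unit ball to $\B$ such that $A(0)\in\partial S$ and $DA(0)$ takes the three co-ordinate directions to the rotational, radial and inward normal directions. Let $\gamma_z$, $z\in\R^2$, be the group of rotations about the axis and dilations about $0$, parametrized so that $z\mapsto\gamma_zA(0)$ and $z\mapsto A(z,0)$ have the same derivative at $0$. Choose $h$, comparable to $1/N$, so that $\gamma_{(2\pi Nh,0)}$ is one full turn. For $0\le s\le s_1=\log(1/h)$, put
\[ \Xi(z,s)=\gamma_{hz}A(0,hs),\qquad \hat g(z,s)=\gamma_{hz}A(u),\quad\mbox{where }u=h\big(E(z,s)-(z,0)\big). \]
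Then $\hat g=\Xi$ for $s\le1$, and $\hat g$ maps $s=s_1$ to $\partial\B$. For large $s$ we have $u=he^s\Lambda(z)$, so $\hat g$ is a tangent function in the sense of \cite{FN}, carried along by $\gamma_{hz}$. Differentiation gives
\[ D\hat g=h\,D\gamma_{hz}\,DA(u)\,\big(DE+O(|u|)\big). \]
Since $|u|\le Che^s$, the error term is negligible for large $N$.

The \emph{wall} is $W=\Xi(\R^2\times[0,1/\log N])$ and the \emph{hole} is $H=S\setminus W$. Let $\varsigma$ be a diffeomorphism from $[0,1/\log N]$ to $[0,s_1]$ that is the identity near $0$ and has $1\le\varsigma'\le L$. Define
\[ g(\Xi(z,s'))=\hat g(z,\varsigma(s'))\ \mbox{ on }W,\qquad g=\mathrm{id}\ \mbox{ outside }S,\qquad f=R\circ g. \]
We use $z$ and the \emph{depth} $s=\varsigma(s')$ as co-ordinates on $W$, and so regard $\Gamma_0$ as a subset of $W$.

Let $x\in W$ have depth $s$, suppose that $y=g(x)\in O$, and let $d$ be the hyperbolic distance from $x$ to $y$. Since $e^d$ is comparable to $1/(1-|u|)$, all singular values of $Dg(x)$ in the $t$-metric are within a factor $L$ of
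\begin{equation}\label{eq:chi}
\chi(x)=e^{s+d}\,\frac{\dist(y,\partial\B)}{t(y)}\ge1.
\end{equation}
The exponential of the hyperbolic distance from $y$ to $S$ is comparable to $r(y)/\dist(y,\partial\B)$, and the distances from $x$ and $y$ to $\partial\B$ agree within a factor $Ce^d$. Hence
\begin{equation}\label{eq:chi2}
C\chi(x)\ge\max\big\{e^sq(y),\ t(x)/t(y),\ t(y)/t(x)\big\}.
\end{equation}
We call $x$ \emph{shallow} if $e^s\le h^{-1/2}$, and \emph{deep} otherwise. The map $g$ moves shallow points by at most $Ch^{1/2}$ in the $t$-metric. This is the only property of $g$ used in the next lemma.

\begin{lemma}\label{lem:shallow}
There is $m_0$, depending only on $\alpha$, such that for large $N$ no $m_0$ consecutive visits of an orbit to $S$ are all shallow.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:rot}, the $R$-orbit of a point of $S$ reaches $S'$ after coming near $S$ a bounded number of times. As long as its visits are shallow, the $f$-orbit stays within $Ch^{1/2}$ of this $R$-orbit. It therefore enters $H$ after a bounded number of visits.
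\end{proof}

The points of the inner face of $W$ that $g$ maps to $c_1$ and $c_2$ are called \emph{zeros} and \emph{poles}. By adjusting $\Lambda$ we may assume that they are not on $\Gamma_0$, so that there are two of each in every period square. Join each of them to the axis by a smooth arc through $H$. We take these \emph{legs} to be disjoint, and invariant as a family under the dilation $\gamma=\gamma_{(0,2\pi h)}$. Let $Y$ be the union of the axis and the legs.

\subsection{The orbit of the branch set}

Let $P$ be the set of points of $O$ on the orbits $f(p),f^2(p),\ldots$ of points $p\in\Gamma_0$, each orbit being followed until it enters $H$ or $\overline U$.

\begin{lemma}\label{lem:P}
For large $N$, we can modify $g$ in the interior of $W\cap g^{-1}(O)$, away from the zeros and poles, so that the estimates above remain valid and
\begin{enumerate}
\item[(i)] $P$ has $t$-distance at least $1/K_N$ from $\Gamma_0\cup Y$;
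\item[(ii)] $Df(p)$ is conformal whenever $p\in P\setminus H$ and $f(p)\in O$.
\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{gate} is a line $z=\mathrm{constant}$ in $W$, and its \emph{foot} is its end on $\partial S$. We shall choose families of gates $\Gamma_1,\ldots,\Gamma_{m_0+1}$ and make $P$ cross $W$ only along these. In the $(z,s)$ co-ordinates, the gates will be separated from one another, from $\Gamma_0$ and from the zeros and poles by amounts independent of $N$. Distances in $O$ refer to the $t$-metric.

Let $p\in\Gamma_i$ have depth $s$, with $\hat g(p)\in O$, and put $\varrho=he^s$. After rescaling by $1/\varrho$, the image of $\Gamma_i$ near $p$ is a smooth curve with bounds independent of $N$. If $\eta$ is small, then the component at $p$ of the pre-image of the ball of radius $\eta\varrho$ about $\hat g(p)$ is small and meets no other curve chosen so far. A \emph{local move} composes $\hat g$, on this component only, with a diffeomorphism supported in the ball. We shall use boundedly many rounds of local moves, with disjoint supports in each round and with rescaled derivatives bounded independently of $N$. These affect only the constants in our estimates. We carry out the first two steps below for $i=0,1,\ldots,m_0$ in turn.

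\emph{Step 1: general position.} Put $S_j=R^{-j}\partial S$. We arrange that the curves $\hat g(\Gamma_i)$ cross each $S_j$ with $1\le j\le2C_0t^{-2}$ transversally, and away from all other $S_{j'}$ with $1\le j'\le6C_0t^{-2}$. This is to hold with uniform margins at the scale $\varrho$.

By Lemma~\ref{lem:rot}, only boundedly many of these surfaces meet one of our balls. The rescaled configurations of a curve and these surfaces form a precompact family, and in every limit the surfaces are pairwise transverse. For each limit, an arbitrarily small move achieves what we want on the middle part of the curve. The conditions are open, so a finite subcover provides uniform margins. Now divide the balls along the curves into boundedly many classes with disjoint supports. Treat the classes in turn, each time using moves that are small compared with the margins already obtained. For $i\ge1$ no move is needed near the feet, by the choice of $\Gamma_i$ in Step 2.

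\emph{Step 2: passing through gates.} Choose a net of gates, separated as described above, whose spacing in $z$ is small compared with the margins from Step 1. This is possible because the projection of $\Gamma_0$ to the $z$-plane is periodic and nowhere dense. By a slight shift, keep the feet at distance $1/K_N$ from the curves $R^{-j}Y$, $1\le j\le2C_0t^{-2}$. Let $\Gamma_{i+1}$ consist of those gates whose feet keep half the margin of Step 1, at the scale $h$, from every $S_j$ with $1\le j\le3C_0t^{-2}$.

Near each crossing of $\hat g(\Gamma_i)$ with $S_j$, make a local move so that, close to $S_j$, the curve runs along $R^{-j}\Xi(\{z\}\times\R)$ for a nearby gate $z$. We take this gate from $\Gamma_{i+1}$ if $e^s\le\frac12h^{-1/2}$. Otherwise we take it from $\Gamma_1$, which is possible because then $\varrho\gg h$. The thickness $Ch/\log N$ of $W$ is smaller than all the margins when $N$ is large. Hence a point of $\Gamma_i$ that returns to $S$ does so in $H$, on $\Gamma_1$ or on $\Gamma_{i+1}$, and for $i\ge1$ the last case requires it to be shallow. By Lemma~\ref{lem:shallow},
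\[ P\cap W\subseteq\Gamma_1\cup\cdots\cup\Gamma_{m_0}. \]

\emph{Step 3: avoiding $Y$.} Suppose that a point $y$ on one of the image curves first enters $S$ at a point $R^jy$ very close to $Y$. Near the surfaces, the curves run along gates. These avoid the zeros and poles, and their feet avoid the rotated copies of $Y$. So $R^jy$ is at distance at least $1/K_N$ from $W$, and $Ry,\ldots,R^{j-1}y$ are at least as far from $S$. We may therefore perturb the curve near $y$ without undoing Step 2. The argument of Step 1, with margins now depending on $N$, moves it off the graph $R^{-j}Y$. This proves (i).

\emph{Step 4: conformality.} Since $f=R$ outside $S$, it remains to make $Dg$ conformal along each gate $z=z_0$. Use the co-ordinates $(s',z)$, in that order. At each point of the gate that maps into $O$, there is a unique upper triangular matrix $T(s')$, with positive diagonal and first entry $1$, such that $Dg\,T$ is conformal. The matrices $T_\tau=(1-\tau)I+\tau T$, $0\le\tau\le1$, satisfy $\|T_\tau^{\pm1}\|\le L$. Precompose $g$ with
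\[ (s',z)\mapsto(s',z_0)+T_\tau(s')(0,z-z_0), \]
where $\tau$ is a function of $\log(|z-z_0|/\rho(s'))$ that decreases very slowly from $1$ to $0$. Here $\rho$ is a very small multiple of a smooth function comparable to $(t\circ g)/t$. The derivative of this map is as close to $T_\tau$ as we please. So it is a diffeomorphism of a thin tapering tube, fixing the gate, and it changes our estimates only by a factor $L$.
\end{proof}

\subsection{The handles}

Let $M$ be large and put $\omega=M^{-9/10}$. Pair the zeros with the poles, equivariantly under $\gamma$, so that $\lev$ drops by $M+O(1)$ from each zero to its pole. Join each pair by a curve that follows the first leg, runs parallel to the axis and returns along the second leg. At most $K_NM$ curves pass any level, so their parallel parts can be placed on a square grid of mesh $M^{-1/2}/K_N$. Each curve reaches its place at its own level, between two rows of the grid. In this way we obtain smooth curves at mutual $t$-distance at least $M^{-1/2}/K_N$, with curvature at most $K_NM^{1/2}$, and invariant as a family under a power of $\gamma$. We keep them so close to $Y$ that they have $t$-distance at least $1/K_N$ from $P$.

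Thicken each curve to a tube $\overline D\times[0,M]$, where $D$ is the unit disc. We use co-ordinates $(\zeta,\tau)$ in which the $t$-metric is within a factor $K_N$ of $(\omega^2|d\zeta|^2+d\tau^2)^{1/2}$. On the tube we define, in model co-ordinates,
\begin{equation}\label{eq:tube}
g(\zeta,\tau)=e^{\vartheta(\tau)}\pi(\zeta),
\end{equation}
where $\pi$ is a fixed diffeomorphism from $\overline D$ to the upper unit hemisphere and $\vartheta$ is decreasing.

The tube is attached to the wall as follows. Take the closed upper half-space together with the cylinder $\overline D\times(-\infty,0]$, with the corner rounded. This maps diffeomorphically onto the closed half-space minus the origin, by the identity on the part of the half-space outside a ball and by $(\zeta,\tau)\mapsto e^\tau\pi(\zeta)$ far down the cylinder. Near a zero $p$, the wall map $g$ extends to a chart. We insert this model in that chart, scaled by $\omega|p|$, and replace $g$ by its composition with the model map. At a pole we do the same after a M\"obius map of $\B$ exchanging $0$ and $\infty$. A \emph{handle} is a tube together with these two junctions, which have $t$-diameter at most $K_N\omega$. The junctions prescribe that $\vartheta'=-1/\omega$ beyond the ends of $[0,M]$ and that
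\[ \vartheta(0)-\vartheta(M)=M-2\log(1/\omega)+O(1). \]

We shall need several choices of $\vartheta$. A \emph{timing} $\nu$ is a pair of non-overlapping intervals in $[0,M]$, called \emph{windows}, with integer ends and length $\lceil\log^3M\rceil$. The corresponding function $\vartheta_\nu$ has slope $-1/\omega$ on the windows and a constant slope on the rest of $[0,M]$, with the corners rounded within distance $\omega$. Since $\omega^{-1}\log^3M=o(M)$, the constant slope is close to $-1$.

A point $x$ of a handle is \emph{fast} if it lies in a junction or $\vartheta'=-1/\omega$ there, and is \emph{slow} otherwise. Suppose that $g(x)\in O$ and write $q=q(g(x))$. By \eqref{eq:tube}, up to factors $K_N$ the singular values of $Dg(x)$ in the $t$-metric are
\begin{equation}\label{eq:handle}
q/\omega,\quad q/\omega,\quad qv,\qquad\mbox{where }1\le v\le1/\omega,\mbox{ and }v=1/\omega\mbox{ if $x$ is fast.}
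\end{equation}

\subsection{Filling the hole}

Fix one timing, the \emph{default}, on all the handles, and let $H'$ be what remains of $H$. The modifications in Lemma~\ref{lem:P} did not change $g$ on $\partial H'$. So $g$ maps $\partial H'$ to $\partial\B$ and commutes there with a power of $\gamma$. Remove $c_1,c_2$ and divide by this dilation. We obtain from $\overline{H'}$ a compact connected manifold $X$, and a branched cover of degree at least three from $\partial X$ to the boundary of the solid torus $\overline D\times S^1$ obtained from the lower half-space. By a BLD deformation in a collar, we may take this cover to be piecewise linear and simple.

To extend it, we use the following theorem of Berstein and Edmonds \cite[\S6]{BE}: if a compact connected oriented three-manifold has connected boundary, then every simple branched cover of degree at least three from its boundary to $S^2$ extends to a piecewise linear branched cover onto the ball.

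The $S^1$-component of our boundary map extends over $X$, in the class of $\lev$. This class is primitive because $H'$ is connected. Let $F$ be a regular level surface whose boundary avoids the branch points. If two components of $F$ bound a complementary region on the same side, then join them by a tube in that region. When this is no longer possible, the components and regions are arranged in a single cycle, which has length one by primitivity. So $F$ is connected, and cutting $X$ along $F$ leaves a connected manifold $X'$. Its boundary is connected too, because every piece of $\partial X$ maps onto an annulus and so meets both copies of $F$. The covering $\partial F\to\partial D$ extends to a simple branched cover $F\to\overline D$. After separating the branch values in a collar, the theorem extends the resulting map of $\partial X'$ over $X'$.

We have now defined $g$ on all of $S^3$, with $g(H')\subset U$. By dilation invariance and the uniformity of our modifications, $g$ is BLD and $r\circ g$ is within a factor $K$ of $r$. Thus $f=R\circ g$ is a non-injective BLD map of $S^3$ that equals $R$ on $\overline U$.

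Around each tube take a slightly longer open tube $V$ of three times the radius. These sets are disjoint balls in $O$ that miss $P$. For each timing $\nu$ there is a bi-Lipschitz homeomorphism $\theta_\nu$, which slides points in the $\tau$-direction and is supported well inside the sets $V$, such that $f_\nu=f\circ\theta_\nu$ has timing $\nu$ on every handle. There are finitely many maps $f_\nu$.

A point $x$ is \emph{dead} for $f_\nu$ if $f_\nu(x)\in\overline U$. It is \emph{active} if it lies in $S$ and is not dead, in which case it lies in the wall or in a handle. Put
\[ w_\nu(x)=\min\big\{t(x),\ t(f_\nu(x)),\ \dist(x,\Gamma_0\cap f^{-1}(O))\big\}. \]
The construction shows that, if $x$ is not dead and $w_\nu(x)>0$, then
\begin{equation}\label{eq:C2}
\|Df_\nu^{\pm1}\|\le K\quad\mbox{and}\quad\|D^2f_\nu\|\le K/w_\nu(x)\quad\mbox{on }B(x,w_\nu(x)/K).
\end{equation}

\section{Expanding behaviour}\label{sect:expanding}

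A \emph{chain} is a sequence $x_{j+1}=f_{\nu_j}(x_j)$. In this section chains lie in $O$, no step is taken from a point of $\Gamma_0$, and expansion is measured in the $t$-metric unless we say otherwise.

\begin{lemma}\label{lem:exp}
The following hold if $N$, and then $M$, are large.
\begin{enumerate}
\item[(i)] A chain with no slow steps, whose active steps have distortions $D_1,\ldots,D_n$, expands every vector by at least $K_N^{-1}\prod(2D_i)^{2/\eps}$.
\item[(ii)] Suppose that $z=f^{j-1}(Ry)\in S$, where $j\ge1$, and that the points $f^i(Ry)$ with $i<j-1$ lie in no handle. Then $f^{j-1}\circ R$ expands every vector, from the metric $|dy|/r(y)$ to the $t$-metric, by at least
\[ K_N^{-1}\exp\big(\tfrac16\,|\log(j\,t(z)^2)|\big). \]
\end{enumerate}
\end{lemma}

\begin{proof}
Consider $n$ consecutive visits to $S$, all in the wall, with values $\chi_1,\ldots,\chi_n$ in \eqref{eq:chi}. By Lemma~\ref{lem:shallow}, among any $m_0$ consecutive ones there is one with $\chi_i\ge h^{-1/2}$. Since $L$ is only a power of $\log N$, the expansion is at least
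\begin{equation}\label{eq:wallexp}
\prod(\chi_i/L)\ge K_N^{-1}\prod(C\chi_i)^{1/2}(2D_i)^{2/\eps}.
\end{equation}
By \eqref{eq:handle}, a fast step has distortion at most $K_N$ and expands by at least $1/(K_N\omega)$. For large $M$ this pays for its own distortion and for one constant in \eqref{eq:wallexp}. Part (i) follows.

In (ii), put $\Pi=q(y)\prod(C\chi_i)$. By \eqref{eq:wallexp} the expansion is at least $\Pi^{1/2}/K_N$. By \eqref{eq:chi2}, all values of $t$ along the chain are within a factor $\Pi$ of $t(z)$, and $r(y)\le\Pi\,t(z)$. Lemma~\ref{lem:rot}(i) gives $j\le(n+1)C_0\Pi^2t(z)^{-2}$. Lemma~\ref{lem:rot}(ii), applied at the first visit to $S$, gives $Cj\ge r(y)^{-2}\ge\Pi^{-2}t(z)^{-2}$. Hence $|\log(j\,t(z)^2)|\le3\log\Pi+C$.
\end{proof}

Part (ii) says that an orbit passing from one handle to another is strongly expanded, unless it arrives at a height that is determined by the time taken. We put the windows at that height.

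\begin{lemma}\label{lem:retime}
There are bi-Lipschitz homeomorphisms $\Theta_k$ of $S^3$, with $\Theta_0=\Theta_1=\mathrm{id}$, such that the maps $F_k=f^k\circ\Theta_k$ have the following properties.
\begin{enumerate}
\item[(i)] On each component of each set $F_k^{-1}(V)$ we have $F_{k+1}=f_\nu\circ F_k$ for a single timing $\nu$. Elsewhere $\Theta_{k+1}=\Theta_k$.
\item[(ii)] If a chain $F_j(x),\ldots,F_k(x)$ has $n$ active steps and its derivative has distortion $D$, then it expands every vector by at least $K^{-1}(2^nD)^{1/\eps}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $\Theta_k$ has been defined. The branch values of $F_k$ lie in $P\cup\overline U$, so $F_k$ maps each component $X$ of $F_k^{-1}(V)$ homeomorphically onto $V$. Once we have chosen a timing $\nu$ for each $X$, we lift $\theta_\nu$ to $X$ and precompose $\Theta_k$ with all these lifts. This defines $\Theta_{k+1}$ and gives (i).

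If no set $F_l(X)$ with $l<k$ meets a handle, then we choose the default. Otherwise let $l$ be the last such time and put $j=k-l$. The part of the tube on which
\[ |\log(j\,t^2)|\le\log^2M \]
lies over at most two $\tau$-intervals of length $K_N\log^2M$. We choose windows that cover the unit neighbourhoods of these in $[0,M]$.

We claim that $F_l(X)\subseteq S$. Each unit range of $\log t$ accounts for length at most $K_N$ of the tube. Integrating Lemma~\ref{lem:exp}(ii) along $V$, we find that $\lev$ varies by at most $K_N$ on $R^{-1}F_{l+1}(X)$. The connected set $F_l(X)$ meets a handle and contains no dead points. If it left $S$, then it would contain points of the wall at $t$-distances $K_N\omega$ and $1/K_N$ from the same zero or pole. The values of $\lev\circ g$ at two such points differ by at least $\log(1/\omega)-K_N$. This is a contradiction for large $M$.

So step $l$ is active for every $x\in X$. By \eqref{eq:chi2} and \eqref{eq:handle}, the map $g\circ\theta_\nu$ used at that step expands by at least $1/K_N$ from the $t$-metric to the metric $|dy|/r(y)$. Now suppose that $x\in X$ has a slow step at time $k$, and that its previous slow step was at time $l'$. Then $l'\le l$. By our choice of windows and both parts of Lemma~\ref{lem:exp}, the expansion from time $l'$ to time $k$ is at least
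\[ K_N^{-1}\exp(\tfrac16\log^2M). \]
It is also at least $K_N^{-1}\prod(2D_i)^{2/\eps}$, the product being over the active steps strictly between $l'$ and $k$. The slow step has distortion at most $K_NM$. Taking the geometric mean of the two bounds, we see that for large $M$ the expansion is at least $\prod(2D_i)^{1/\eps}$, now with step $l'$ included and with no constant. Multiplying these estimates, and applying Lemma~\ref{lem:exp}(i) at the two ends of the chain, we obtain (ii).
\end{proof}

\section{Distortion and volume estimates}\label{sect:distortion}

We identify $S^3$ with $\R^3\cup\{\infty\}$ by stereographic projection from a point of $U$. Since $f$ is not smooth in the hole, it is convenient to stop orbits when they die. Let $G_k(x)=F_k(x)$ up to the first time at which $F_k(x)$ is dead, and let $G_k(x)$ remain constant afterwards. Write $w_k(x)=w_\nu(G_k(x))$, where $\nu$ is the timing in use, which also remains constant after death. If $w_j(x)>0$ for $j<k$, then $G_k$ is smooth near $x$. For a vector $\xi$ we then put
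\[ \sigma_k(x,\xi)=\frac{|DG_k(x)\xi|}{w_k(x)},\qquad u_k(x,\xi)=\frac{|DG_k(x)\xi|}{t(G_k(x))}\le\sigma_k(x,\xi), \]
and we let $D(j,k)$ be the distortion of $DG_k(x)DG_j(x)^{-1}$. Our first aim is to show that, with $\sigma^*=\max_{j<k}\sigma_j$,
\begin{equation}\label{eq:DS}
D(j,k)\le K(\sigma^*/\sigma_j)^\eps\quad(j<k),\qquad\sum_{j<k,\ j\text{ active}}\sigma_j^{1/2}\le K(\sigma^*)^{1/2}.
\end{equation}

\begin{lemma}\label{lem:koebe}
There is $\kappa>0$ with the following property. Suppose that \eqref{eq:DS} holds at $x$ for all vectors and all times up to $k$. Let $\E$ be an ellipsoid of diameter at most $\kappa$ on which $\sigma_j(x,\cdot)\le\kappa$ for all $j<k$. Then $G_k$ is a smooth embedding of $x+\E$. On this set, $|DG_j\xi|$ for $j\le k$ and $w_j$ for $j<k$ are within a factor $2$ of their values at $x$.
\end{lemma}

\begin{proof}
We move along a segment from $x$ to $x+\xi$, where $\xi\in\E$, for as long as the comparisons hold. At each time $j<k$, the image of the segment has length at most $2\kappa w_j(x)$. For small $\kappa$ a single timing therefore applies to it, and either it is dead or \eqref{eq:C2} holds on it. The powers of $R$ are conformal and uniformly smooth, so we may group them with the neighbouring active steps. The chain rule and \eqref{eq:DS} give
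\[ \|(\partial_\xi DG_k)DG_k^{-1}\|\le K\sum D(j,k)\sigma_j\le K\sum(\sigma^*\sigma_j)^{1/2}\le K\kappa, \]
where the sums are over $j=0$ and the active $j<k$. The same holds at earlier times. For small $\kappa$, the comparisons thus hold with a factor less than $2$, and so they persist along the whole segment. Each step is injective on the ball in question, by \eqref{eq:C2}.
\end{proof}

The next lemma shows that passing near the branch set does no harm.

\begin{lemma}\label{lem:shadow}
Let $B=B(y,\rho)$, where $\rho\ge w_\nu(y)$. Put $\Phi_0=\mathrm{id}$ and $\Phi_i=f^{i-1}\circ f_\nu$. Then there are $l\ge0$ and $\rho'>0$ such that the following hold on $B$.
\begin{enumerate}
\item[(i)] The maps $\Phi_1,\ldots,\Phi_l$ have distortion at most $K$. The map $\Phi_l$ has multiplicity at most $K$, and its singular values are within a factor $K$ of $\rho'/\rho$.
\item[(ii)] Either $t\circ\Phi_l\le K\rho'$ or $\Phi_l(B)\subset U$.
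\item[(iii)] For $0<i<l$, the set $\Phi_i(B)$ lies in $O$ at $t$-distance at least $1/K$ from $\Gamma_0$ and from every $V$, and
\[ \frac{\|D\Phi_i\|}{w_\nu\circ\Phi_i}\le\frac K\rho+K\frac{\|D\Phi_l\|}{t\circ\Phi_l}. \]
\end{enumerate}
\end{lemma}

\begin{proof}
If $\rho\ge t(y)$ take $l=0$, and if $\rho\ge t(f_\nu(y))$ take $l=1$. Otherwise $f_\nu(B)\subseteq B(p,K\rho)$ for some $p\in P$. Put $p_i=f^{i-1}(p)$ and $\rho_i=K\rho\|Df^{i-1}(p)\|$.

By Lemma~\ref{lem:P}, the orbit of $p$ has $D(j,k)=1$, and $\sigma_j\le K(u_j+u_{j+1})$ at active times. By Lemma~\ref{lem:retime}, $u_j$ grows geometrically along the active times. So \eqref{eq:DS} holds at $p$. There is a first $i$ for which $p_i$ is dead or $\rho_i>\kappa w_\nu(p_i)/K$. By Lemma~\ref{lem:koebe}, the map $f^{i-1}$ is injective on $B(p,K\rho)$, with derivative comparable to its value at $p$.

Let $\rho'=\rho_i$. If $\rho_i\ge t(p_i)/K'$, for a suitably large constant $K'$, then take $l=i$. If not, the ball is still far from $\Gamma_0$ and from every $V$, and either $t(f(p_i))\le K\rho_i$ or the ball is mapped into $U$. In this case take $l=i+1$.
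\end{proof}

\begin{lemma}\label{lem:DS}
The estimates \eqref{eq:DS} hold whenever $w_j(x)>0$ for all $j<k$.
\end{lemma}

\begin{proof}
Fix $j<k$ such that $G_j(x)$ is not dead, and apply Lemma~\ref{lem:shadow} to $B(G_j(x),w_j(x))$. If $j+l\ge k$, or if the orbit has died by time $j+l$, then $D(j,k)\le K$. Otherwise $u_{j+l}\ge\sigma_j/K$, and Lemma~\ref{lem:retime} gives
\[ D(j,k)\le KD(j+l,k-1)\le K(u_{k-1}/u_{j+l})^\eps\le K(\sigma^*/\sigma_j)^\eps. \]

Call an active time \emph{exceptional} if the orbit is then closer to $\Gamma_0$ than Lemma~\ref{lem:shadow}(iii) allows. At other active times, $\sigma_j\le K(u_j+u_{j+1})$. If $j<j'$ are consecutive exceptional times, then $j'\ge j+l$, and so $\sigma_j\le Ku_{j+l}\le Ku_{j'}$. The second estimate follows, since $u_j\le\sigma^*$ grows geometrically along the active times.
\end{proof}

We turn to the volume of the set of points that survive for a long time. Define, almost everywhere,
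\[ Q_\nu(x)=\sup\frac{\|D(f_{\nu_{k-1}}\circ\cdots\circ f_{\nu_0})(x)\|}{w_{\nu_k}(x_k)}, \]
where the supremum is over all $k\ge0$ and all chains with $x_0=x$ and $\nu_0=\nu$. Put $Q=\max_\nu Q_\nu$. The proof of the next lemma contains our last requirements on $N$ and $M$.

\begin{lemma}\label{lem:tail}
If $\rho\ge w_\nu(y)$, then $\int_{B(y,\rho)}Q_\nu^{1/3}\le K\rho^{8/3}$.
\end{lemma}

\begin{proof}
We first prove the same estimate for $Q$ on a ball $B=B(y,t(y)/2)\subset O$. In this part, derivatives and the volume $\mu$ are those of the $t$-metric. For a function $\varphi$ on $S$, let
\[ \cL\varphi(z)=\sum\varphi(x)\frac{\|Df_\nu(x)\|^{1/2}}{\det Df_\nu(x)}. \]
The sum is over the distinct one-jets of the maps $f_\nu$ at active points $x$ whose next visit to $S$ is at $z$. We split $\cL$ into its shallow, deep and handle parts. The point $y'=R^{-1}f_\nu(x)$ is one of the points $R^{-j}z$ with $j\le C_0t(z)^{-2}$. By Lemma~\ref{lem:rot}(ii), the sum of $q(y')^{-5/2}$ over these is at most $C$. We fix $y'$ and write $q=q(y')$.

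Divide the wall into cells, each the product of a period square and a unit interval of depth. The multiplicity of $g$ on a cell is at most $L$, and each pre-image has weight at most $L\chi^{-5/2}$. At depth about $i<s_1-1$, at most $Ce^{2i}$ cells can cover $y'$, and there $C\chi\ge e^iq$. In the last layer, for each $i\ge0$, at most $Ch^{-2}$ cells have hyperbolic distance from $y'$ exceeding that of $S$ by about $i$, and there $C\chi\ge h^{-1}e^iq$. Summing, we find that the shallow and deep parts of $\cL$ have norms at most $L$ and $Lh^{1/4}$ on $L^\infty$.

At most $K_NM$ handles cover $y'$. In each of them, as $\nu$ varies, there are at most $CM$ fast jets over $y'$. There are at most $C$ slow ones, because away from the corners a slow jet is determined by the number of windows that precede it, and only boundedly many corners can lie over $y'$. By \eqref{eq:handle}, the handle part has norm at most
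\[ K_NM\big(\omega^{3/2}+M\omega^{5/2}\big)\le K_NM^{-1/4}. \]
The $m_0$th power of the shallow part is zero, by Lemma~\ref{lem:shallow}. Hence $\|\cL^{m_0}\|\le\frac12$ if $N$ and then $M$ are large.

For a chain starting in $B$, let $z_0,z_1,\ldots$ be its visits to $S$, and let $\Pi_n$ be the product of the norms of the derivatives at $z_0,\ldots,z_{n-1}$. The map from $B$ to $z_0$ is a piecewise isometry of bounded multiplicity. So, for $\varphi\ge0$, a change of variables gives
\[ \int_B\sup\big(\Pi_n^{1/2}\varphi(z_n)\big)\,d\mu\le K2^{-n/m_0}\int_S\varphi\,d\mu, \]
the supremum being over chains. By \eqref{eq:wallexp} and \eqref{eq:handle}, we have $\Pi_n\ge1/K$. If $\Pi_n\le2^i$, where $i\ge0$, then $|\log(t(z_n)/t(y))|\le K(n+i+1)$, because $g$ changes $r$ by a bounded factor and $q\circ g\le K\|Dg\|$. Put $b=\max_\nu t/w_\nu$. As the maps $f_\nu$ are BLD, the integral of $b^{1/3}$ over any unit range of $\log t$ in $S$ is at most $K$. Also $t(y)Q\le K\sup\Pi_nb(z_n)$. Splitting according to the dyadic size of $\Pi_n$, we obtain
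\[ \int_B(t(y)Q)^{1/3}\,d\mu\le K\sum_{n,i\ge0}2^{-n/m_0}2^{-i/6}(n+i+1)\le K, \]
as required.

We return to the spherical metric. On $U$ we have $Q=1/t$. Since $\frac83>2$, a Whitney decomposition relative to $\partial U$ now gives the estimate for $Q$ on every ball $B(y,\rho)$ that satisfies $t(y)\le K\rho$ or lies in $U$. In the general case, Lemma~\ref{lem:shadow} shows that
\[ Q_\nu\le\frac1{w_\nu}+\frac K\rho+K\frac{\rho'}{\rho}\,Q\circ\Phi_l. \]
The integral of $w_\nu^{-1/3}$ over any ball of radius $\rho$ is at most $K\rho^{8/3}$. The last term is dealt with by a change of variables and the case just proved.
\end{proof}

In particular, $Q$ is finite almost everywhere. By Lemmas~\ref{lem:rot}(i) and \ref{lem:retime}, it follows that
\begin{equation}\label{eq:ae}
\bigcup_kF_k^{-1}(U)\mbox{ has full measure in }S^3.
\end{equation}

\section{Proof of Theorem \ref{thm:main}}\label{sect:proof}

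Fix disjoint closed balls $B_0,B_1\subset U$. Let $\E_0$ be a very small ball centred at the origin, and then take $\lambda$ large. We first straighten each map $F_n$ separately, and then pass to a limit.

\subsection{Straightening $F_n$}

Fix $n\ge1$. For an ellipsoid $\E$, let $k(x,\E)$ be the first $k<n$ such that $\sigma_k(x,\xi)>\kappa$ for some $\xi\in\E$, or $n$ if there is none. Here $\sigma_k=\infty$ if $w_k=0$. Put $k_0(x)=0$ and $\E_0(x)=\E_0$, and define
\[ k_{i+1}(x)=k\big(x,\Delta^2\lambda^{-1}\E_i(x)\big),\qquad Z_{i+1}=\{x:k_{i+1}(x)<n\}. \]
Let $\E_{i+1}(x)$ be the ellipsoid of volume $\lambda^{-3(i+1)}\vol\E_0$ that $DG_{k_{i+1}(x)}(x)$ maps to a round ball. We verify the hypotheses of Theorem~\ref{thm:straight}. Near points of $U$ far from $\partial U$, every $G_k$ is the identity, the ellipsoids are balls and there are no points of $Z_1$. We may therefore work in a bounded set, on which $k(x,\lambda\E_0)=0$.

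Consider the interval of times
\[ I_i(x)=\big[\,k(x,\lambda\E_i(x)),\ k(x,\lambda^{-1}\E_i(x))\,\big]. \]
If its left end $j$ is less than $n$, then some $\xi\in\E_i(x)$ has $\sigma_j>\kappa/\lambda$, while $\sigma_l\le\kappa\lambda$ at all times $l$ before its right end. So \eqref{eq:DS} gives
\begin{equation}\label{eq:I}
D(k,k')\le K\lambda^{4\eps}\le\Delta/4\quad\mbox{for all }k,k'\in I_i(x).
\end{equation}
Clearly $k_{i+1}(x)\in I_i(x)$. If also $k_i(x)\in I_i(x)$, then \eqref{eq:I} gives (b) at stage $i$, and hence
\begin{equation}\label{eq:k}
k(x,\Delta^3\E_{i+1}(x))\le k_{i+1}(x)\le k(x,\Delta\E_{i+1}(x)).
\end{equation}
Thus $k_{i+1}(x)\in I_{i+1}(x)$, and (b) follows by induction. The times $k_i(x)$ are non-decreasing in $i$, so the sets $Z_i$ are nested.

Assume that (a) holds at stage $i$, and let $y\in x+\E_{i+1}(x)$ and $k=k_{i+1}(x)$. By Lemma~\ref{lem:koebe}, the lengths $|DG_k(y)\xi|$ and $|DG_k(x)\xi|$ agree within a factor $2$, and $k\le k(y,\lambda^{-1}\E_i(y))$. If we had $k<k(y,\lambda\E_i(y))$, then the same lemma applied at $y$ would give $k_{i+1}(x)>k$. So $k\in I_i(y)$, and \eqref{eq:I} at $y$ yields (a) at stage $i+1$.

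For (c), put $k=k_i(x)$ and $\E=\E_i(x)$. Lemma~\ref{lem:koebe} shows that
\begin{equation}\label{eq:done}
Z_{i+1}\cap(x+\E_i(x))=\emptyset\quad\mbox{if }k_i(x)=n.
\end{equation}
So suppose that $k<n$, and let $\rho$ be the radius of the ball $DG_k(x)\E$. By \eqref{eq:k} and Lemma~\ref{lem:koebe}, the map $G_k=F_k$ embeds $x+2\E$ in $B(G_k(x),4\rho)$, with Jacobian constant up to a bounded factor, and $\Delta^3\rho\ge\kappa w_k(x)$.

Let $y'$ lie in the set described in (c). Then $\sigma_j(y',\xi)>\kappa$ for some $\xi\in\delta\E$ and some $j<n$. Otherwise Lemma~\ref{lem:koebe} at $y'$ would show that $y'+\delta\E$ contains no point of $Z_{i+1}\cap(x+\E)$. Necessarily $j\ge k$, and so
\[ \rho\,Q_\nu(G_k(y'))\ge\kappa/(2\delta) \]
for almost every such $y'$, where $\nu$ is the timing used by $y'$ at time $k$. Either one timing serves for all of $x+2\E$, or $K\rho\ge t(G_k(x))$. In both cases Lemma~\ref{lem:tail} applies, for the relevant timings, to the ball of radius $K\Delta^3\rho$ about $G_k(x)$. By Chebyshev's inequality, the set in (c) has volume at most $K\Delta^8\delta^{1/3}\vol\E\le\delta^{1/4}\vol\E$.

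Let $\phi_i$ be the diffeomorphisms given by Theorem~\ref{thm:straight}. Suppose that $i$ is the first index for which $x\notin Z_i$. Then all later ellipsoids at $x$ are multiples of $\E_i(x)$. By \eqref{eq:done}, (a) and (b), the maps $\phi_j$ with $j\ge i+1$ all agree near $x$. It follows that $e_j\le\lambda^{25}$ everywhere and for all $j$.

For our fixed $n$, the ellipsoids $\E_j(x)$ have bounded eccentricity, so the $\phi_j$ are uniformly quasiconformal. They converge to a quasiconformal map $\phi^{(n)}$. Almost every $x$ has $w_j(x)>0$ for all $j<n$, and so lies outside some $Z_i$. At such a point, $DG_n(x)$ maps $\E_i(x)$ to a round ball, and $F_n$ differs from $G_n$ by at most one map $f_\nu$ and a rotation. We conclude that, with $\psi_n=\phi^{(n)}\circ\Theta_n^{-1}$,
\begin{equation}\label{eq:uniform}
f^n\circ\psi_n^{-1}=F_n\circ(\phi^{(n)})^{-1}\mbox{ is quasiregular, with dilatation bounded independently of }n.
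\end{equation}

\subsection{The limit}

We claim that, for each $i$, the data with index at most $i$ are the same for all large $n$. Indeed, the ellipsoids used up to that stage contain a fixed ball. While $\sigma_k\le\kappa$ on this ball, Lemma~\ref{lem:retime} bounds the number of active steps. This bounds $|DG_k\xi|$ from below, and hence also $t(G_k(x))$. By Lemma~\ref{lem:rot}(i), the orbit must then die within a bounded time, after which $\sigma_k$ is constant. This proves the claim.

By parts (i) and (iii) of Theorem~\ref{thm:straight}, the maps $\phi^{(n)}$ therefore converge uniformly to a continuous surjection $\phi$ of $S^3$. On each compact subset of $U$ we have $\phi^{(n)}=\phi$ for all large $n$. Hence $\phi$ is injective on $U$, and it is quasiconformal there by \eqref{eq:uniform}. For the same reason, $\phi(O)$ is disjoint from $\phi(U)$.

Put $U^*=\bigcup_kf^{-k}(U)$. By Lemma~\ref{lem:retime}(i), we have $\Theta_n^{-1}=\Theta_k^{-1}$ on $f^{-k}(U)$ for $n\ge k$. So $\psi_n$ converges pointwise on $U^*$ to a map $\psi$, which equals $\phi$ on $U$. The set $\psi(U^*)=\phi(\bigcup_kF_k^{-1}(U))$ is dense, by \eqref{eq:ae}.

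Now consider the maps
\[ \tilde f_n=\psi_n\circ f\circ\psi_{n+1}^{-1}. \]
They satisfy
\[ (f^n\circ\psi_n^{-1})\circ(\tilde f_n\circ\cdots\circ\tilde f_{n+j-1})=f^{n+j}\circ\psi_{n+j}^{-1}. \]
By \eqref{eq:uniform}, there is one constant $K^*$ such that every composition $\tilde f_n\circ\cdots\circ\tilde f_{n+j-1}$ is $K^*$-quasiregular.

The balls $B_0,B_1$ and their pre-images under $f$ are compact subsets of the open set $f^{-1}(U)$. If $\E_0$ was chosen small enough, then every $\psi_n$ is the identity on them. So $\tilde f_n^{-1}(B_a)=f^{-1}(B_a)$ for $a=0,1$, and $\tilde f_n=f$ on these two disjoint compact sets. Every point thus has a neighbourhood on which all the $\tilde f_n$ omit one of the balls. By Miniowitz's version of Montel's theorem \cite{Mi}, the sequence $(\tilde f_n)$ is normal. Any limit $\tilde f$ satisfies
\[ \tilde f\circ\psi=\psi\circ f\quad\mbox{on }U^*. \]
As $\psi(U^*)$ is dense, the limit is unique, and the whole sequence converges uniformly. Consequently $\tilde f^j=\lim_n\tilde f_n\circ\cdots\circ\tilde f_{n+j-1}$ is $K^*$-quasiregular for every $j$. Also $\tilde f$ is not injective, since it agrees with $f$ on $f^{-1}(B_0)$.

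On $\psi(U)$ we have $\tilde f=\psi\circ R\circ\psi^{-1}$. So $\psi(U)$ lies in an invariant Fatou component $\Omega$ on which the iterates have a non-constant limit. By Theorem A, the map $\tilde f$ is injective on $\Omega$. If $\Omega\ne\psi(U)$, then $\Omega$ contains a point $\phi(p)$ with $p\in\partial U$. By \eqref{eq:ae}, it then contains a point $\phi(x)$ with $x\in O$ and $F_k(x)\in U$ for some $k$. This point lies outside $\psi(U)$ but is mapped into $\psi(U)=\tilde f^k(\psi(U))$ by $\tilde f^k$, which contradicts injectivity. Therefore $\Omega=\psi(U)$, and Theorem~\ref{thm:main} is proved. \qed

\end{document}
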